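# Solenoids of tempered type are rare in analytic families of multimodal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smania proved that in a generic analytic family of multimodal maps with quadratic critical points and negative Schwarzian derivative, almost no map has a solenoidal attractor with bounded combinatorics. We extend this to a residual class of unbounded combinatorial types. We treat every analytic family and all even critical orders, without a Schwarzian hypothesis. We also strengthen "measure zero" to σ-porosity and, for bounded type, to a drop in Hausdorff dimension. The main step is a proof that multimodal renormalization expands vertical directions exponentially for all combinatorics.

## 1. Results

Let $f$ be a non-constant real-analytic function on an open interval $M$. A *solenoid* $\Lambda$ is the intersection of a decreasing sequence of cycles of pairwise disjoint compact intervals whose periods tend to infinity. Allowing the intervals to touch, as in [S], gives the same sets, since touching intervals can be merged in pairs.

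There are no wandering intervals [MS], so $\Lambda$ is a Cantor set on which $f$ acts as an odometer. It contains a critical point. We call $\Lambda$ *even* if all its critical points have even order. This always holds for multimodal maps as defined in [S].

Call $q$ a *period* of $\Lambda$ if $\Lambda$ splits into $q$ closed, cyclically permuted pieces with disjoint convex hulls. Any two such partitions are nested: otherwise two disjoint intervals would each meet both of two other disjoint intervals. List the periods as $1=q_0<q_1<\cdots$ and put $p_n=q_n/q_{n-1}$. The solenoid has *bounded type* if $\sup p_n<\infty$. It is *tempered* if
$$\inf_{P}\ \liminf_{n\to\infty}\ \frac1n\sum_{k\le n,\ p_k>P}p_k=0 .$$

Bounded sequences are tempered. So is almost every sample of any stationary process with finite mean. Tempered sequences are residual in $\{2,3,\dots\}^{\mathbb N}$, whereas bounded sequences are meagre. They can grow arbitrarily fast along a subsequence.

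### Previous results

For unimodal maps, infinitely renormalizable parameters have measure zero in non-trivial analytic families [L2, ALM, C]. De Faria, de Melo and Pinto [FMP] proved a dimension drop for bounded type in generic unimodal families.

For solenoids with several critical points, the best result I know is Smania's [S]. Bounded type has measure zero in generic analytic families with quadratic critical points and negative Schwarzian, and in certain transversal families, including the cubic family.

Smania asks about unbounded combinatorics and identifies the directions transversal to hybrid classes as the main difficulty. Wang [W], following Avila and Lyubich [AL], has since constructed the full multimodal horseshoe and proved contraction along hybrid classes.

### New results

A solenoid $\Lambda$ of $f_{\lambda_0}$ is *persistent* in a family $f_\lambda$ if every nearby $f_\lambda$ has a solenoid conjugate to $\Lambda$ by an increasing map that tends to the identity as $\lambda\to\lambda_0$.

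A set $E\subset\mathbb R^d$ is *porous* if for each $x\in E$ there are $\eta>0$ and arbitrarily small $r$ such that $B(x,r)\setminus E$ contains a ball of radius $\eta r$. A countable union of porous sets is *σ-porous*. Such a set has Lebesgue measure zero.

**Theorem A.** *Let $f_\lambda$, with $\lambda$ in an open subset of $\mathbb R^d$, be any real-analytic family of non-constant functions on $M$.*

1. *The set of $\lambda$ for which $f_\lambda$ has a non-persistent tempered even solenoid is σ-porous.*
2. *The set of $\lambda$ for which $f_\lambda$ has a non-persistent even solenoid of bounded type is a countable union of sets of Hausdorff dimension less than $d$.*

Let $D\supset[-1,1]$ be a bounded real-symmetric domain. Consider the affine Banach space of holomorphic functions on $D$, continuous on $\overline D$, with $f(\pm1)=-1$. Let $\mathcal A$ be the set of real maps in it that send $(-1,1)$ into itself, satisfy $f'(\pm1)\ne0$, and have only quadratic critical points in $[-1,1]$.

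As in [S], an *analytic family in $\mathcal A$* is a continuous map from $\overline{\mathbb D}^d$ to this space, holomorphic on $\mathbb D^d$, that sends $[-1,1]^d$ into $\mathcal A$. Families carry the sup norm.

**Theorem B.** *In each family below, the parameters with a tempered solenoid form a σ-porous set. Those with a solenoid of bounded type form a countable union of sets of less than full dimension.*

1. *A generic analytic family in $\mathcal A$.*
2. *The real polynomials of any given degree, and the cubic family $x^3-3a^2x+b$.*

This contains Theorems A and C of [S].

Theorem C below (§4) gives exponential expansion of vertical vectors with **no** restriction on the combinatorics. I do not prove the measure statement for all combinatorics. Temperedness is needed to select suitable scales in §6.

### Quoted results

Besides standard one-dimensional and holomorphic dynamics [MS, Mc], we use three results.

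**(CB) Complex bounds** ([Sh]; [CST, Theorem 1.1 and Remark (c)]). Let $c$ be a critical point in an even solenoid. There is $m>0$ such that the following holds for every large period $q$. Let $J_0\ni c,\ J_1,\dots,J_q=J_0$ be the hulls of the pieces. There are real-symmetric topological discs $W_j\supset J_j$ such that $f:W_j\to W_{j+1}$ is proper with no critical point outside $J_j$, $W_0\Subset W_q$, and $\operatorname{mod}(W_q\setminus \overline{W_0})\ge m$.

**(QS) Quasisymmetric rigidity** ([CS, Theorem 1.1]). Suppose two real-analytic self-maps of a compact interval have no parabolic cycles and are conjugate by a homeomorphism matching their critical points and critical orders. Then they are quasisymmetrically conjugate.

**(DH) Density of hyperbolicity** ([KSS]). Among real polynomials of a given degree, those whose real critical points all tend to attracting cycles or to infinity are dense. This is used only for Theorem B(2).

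We do not use Smania's hyperbolicity theorem. Cancellation in the push-forward of quadratic differentials is Thurston's idea, used for transversality by Epstein, Levin and Tsujii. Towers come from Sullivan and McMullen. Vertical vectors and the projection to a hybrid class come from Lyubich [L1].

## 2. Towers

A *chain* is a holomorphic map $G:U\to V$ on a disjoint union of $b$ planes indexed by $\mathbb Z/b$. Here $U_i\Subset V_i$ are Jordan discs, and $G:U_i\to V_{i+1}$ is proper of even degree $\ell_i$, with $0$ as its only critical point. These are the polynomial-like extended maps of [S]. Let $K$ be the non-escaping set.

A chain is *normalized* if $G(z)=a_i+z^{\ell_i}+O(z^{\ell_i+1})$ in plane $i$. A real chain is normalized by a unique real linear rescaling of each plane.

For a normalized real chain with non-escaping critical points, $I=K\cap\mathbb R$ consists of $b$ intervals. Both endpoints of each are mapped to the right endpoint of the next. If all critical points lie in a solenoid, there are no attracting cycles, parabolic cycles or Siegel discs. In that case $K$ has empty interior and all real cycles repel.

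A *tower* is a sequence of normalized real chains $G_k:V_k^1\to V_k^0$, $k\ge0$, of the following kind. The critical points of $G_0$ lie in one solenoid $\Lambda$. There are successively finer cyclic partitions of $\Lambda$, with families of disjoint hulls $\mathcal J_k$, where $\#\mathcal J_0=b$. The chain $G_k$ is the normalized extension of the first return map to the $b$ critical hulls in $\mathcal J_k$.

We identify planes of different levels by the rescalings, and put $V_k^j=G_k^{-j}(V_k^0)$. For a critical hull $J\in\mathcal J_k$, let $W_J$ be the component of $V_k^0$ containing it. For a non-critical hull, let $W_J$ be the univalent pull-back of such a component under the first landing map. We require the following, with constants independent of $k$.

* **(T1)** Every sequence of the chains $G_k$ has a subsequence converging to a chain. The boundaries are analytic curves and converge analytically. The maps converge on a neighbourhood of the closed domains.
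* **(T2)** $W_J\cap\Lambda=J\cap\Lambda$. The disc $W_J$ contains the $\kappa|J|$-neighbourhood of $J$ and has diameter at most $C|J|$.
* **(T3)** If $J\in\mathcal J_{k+1}$ lies in $J'\in\mathcal J_k$, then $e^{-CP_k}\le |J|/|J'|\le\varepsilon_0$.

Here $P_k\ge1$ are given numbers, and $\varepsilon_0$ is small in terms of (T1) and (T2). In particular, the discs $W_J$ of deeper levels over critical hulls of level $k$ lie in $V_k^5$.

**Lemma 1.** *Every even solenoid has levels $n_0<n_1<\cdots$ with bounded gaps whose return maps form a tower, with $P_k=\sum_{n_k<n\le n_{k+1}}p_n$.*

*Proof.* **Compactness.** In (CB), cut $W_q\setminus \overline{W_0}$ into $b$ annuli of equal modulus by discs $W_0=D_0\Subset\dots\Subset D_b=W_q$. Let $c=c_1,\dots,c_b$ be the critical points in their order of visit. Put $V_1=D_1$, and for $i\ge2$ let $V_i$ be the pull-back of $D_{b+2-i}$ to $c_i$.

This gives a chain with definite moduli at each large level $n$. When the components of $K$ are scaled to diameter one, these chains are precompact, as in [Mc, Theorem 5.8]. Their leading coefficients at $0$ are then bounded above and below, so the normalized chains are also precompact. Shrinking $V$ slightly gives (T1).

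**Sizes.** At large levels each hull is mapped onto the next. The critical hulls have normalized length comparable to $1$. Otherwise a limit chain would permute its critical points, and nearby chains would have an attracting cycle.

In the planes of level $n$ there are $bp$ hulls of level $n+1$, where $p=p_{n+1}$. They satisfy $|G(J)|\le C|J|$, and the critical ones satisfy $|G(J)|\le C|J|^2$. Going around the cycle gives $|J|\ge C^{-bp}$ for critical hulls, and then $|J|\ge C^{-2bp}$ for all of them. By Koebe's theorem, every hull of level $n+1$ has relative length at least $e^{-Cp}$ in its parent.

**Separation.** Let $q=q_n$ and $g=f^q$. Let $I_j\supset J_j$ be the real traces of the components of $K$ and of their pull-backs along the cycle. Then $f(\partial I_j)\subset\partial I_{j+1}$.

These intervals have disjoint interiors. Indeed, a non-degenerate intersection would be $g$-invariant with only repelling cycles, so it would contain a critical point of $g$. Its critical value would lie in two different pieces of $\Lambda$.

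Call $n$ *good* if $p_n>2$ or $p_{n+1}=2$. Of any two consecutive levels, one is good. Let $I_0$ be a critical interval and $V$ its disc. We claim that $\Lambda\cap g^{-3}(V)\subset I_0$ at a good level, where $g^{-3}$ refers to the polynomial-like restriction.

If not, applying $g$ once gives a point $x\in\Lambda\cap g^{-2}(V)$ to the right of the fixed endpoint $\beta$ of $I_0$. Then $x<g(x)<g^2(x)$.

* If $p_{n+1}=2$, this contradicts the disjointness of the hulls of level $n+1$.
* Suppose $p_n>2$. Let $x\in I_j$ and let $y\in[\beta,x]$ be the left endpoint of $I_j$. If $y>\beta$, then $y<g(y)<g^2(y)$ would be three endpoints of $I_j$. So $y=\beta$, and $I_i$ touches $I_{i+j}$ for every $i$. This forces $2j=q$. Merging the pairs shows that $q/2$ is a period, so $p_n=2$, a contradiction.

Thus, at good levels, replacing $V$ by $G^{-3b}(V)$ gives $W_J\cap\Lambda=J\cap\Lambda$ for critical hulls. It follows for all hulls because $f|\Lambda$ is injective. Koebe's theorem gives the rest of (T2).

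By (T2), a hull of a good level has relative length at most $(1+\kappa)^{-1}$ in its parent. Taking every $N$-th good level, for a large fixed $N$, gives (T3). ∎

## 3. Decay of Poincaré series

This section does not use the lower bound in (T3).

Functions $\psi,\Phi$ are treated as quadratic differentials, so $h^*\psi=(\psi\circ h)(h')^2$, including under changes of level. Their absolute values are area densities. Put
$$T_k\psi(z)=\sum_{G_k(y)=z}\frac{\psi(y)}{G_k'(y)^2}.$$
At level $k$, the norm $\|\cdot\|$ is the sup norm on $V_k^2$ in normalized coordinates.

For bounded holomorphic $\psi$ on $V_k^2$, define
$$\Phi=\sum_{m\ge0}T_k^m\psi=\sum_h h^*\psi ,$$
where $h$ runs over the inverse branches of all iterates of $G_k$.

The iterated preimages of a fundamental annulus are disjoint, so $\sum_h|h'|^2$ converges there. By Koebe's theorem it converges locally uniformly on $V_k^2\setminus\Lambda$. Thus $\Phi$ is holomorphic on that set, $\Phi=\psi+T_k\Phi$, and
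$$\int_{V_k^j\setminus V_k^{j+1}}|\Phi|\le\int_{V_k^2}|\psi|\qquad(j\ge2).\tag{1}$$

**Proposition 2.** *For $l>k$, the differential $\psi_l=\Phi-T_l\Phi$ is holomorphic on $V_l^0$, and $\Phi=\sum_mT_l^m\psi_l$ on $V_l^2\setminus\Lambda$. There are $C$ and $\theta<1$, independent of $k,l,\psi$, such that*
$$\|\psi_l\|\le C\theta^{l-k}\|\psi\|.$$

*Proof.* **Step 1: decomposition.** On a component of $V_l^0$, let $h_0=\mathrm{id}$. Let $h_1,h_2,\dots$ be the finitely many inverse branches of $G_k,G_k^2,\dots$ onto the immediately preceding non-critical discs $W_J$, $J\in\mathcal J_l$. The full preimage of the last disc is a component of $V_l^1$.

A *side branch* follows some $h_j$ other than the last, and then takes a preimage different from $h_{j+1}$. Repeated use of $\Phi=\psi+T_k\Phi$ gives
$$\psi_l=\sum_jh_j^*\psi+\sum_{h\text{ side}}h^*\Phi .\tag{2}$$
The images of side branches miss $\Lambda$, by (T2) and the injectivity of $G_k|\Lambda$. So $\psi_l$ is holomorphic.

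Also $T_l^m\Phi\to0$, since it is part of the tail of an absolutely convergent series. This gives the series at level $l$.

**Step 2: the total cancellation is bounded.** Put $\psi_k=\psi$ and
$$\mathcal L_l=T_l|\Phi|+|\psi_l|-|\Phi|\ \ge0\qquad(l\ge k),$$
where $T_l$ also denotes push-forward of densities.

For $0<\zeta<1$, the series $\Phi_\zeta=\sum\zeta^mT_k^m\psi$ is integrable, and
$$\int_{V_k^2}\big(\zeta T_k|\Phi_\zeta|+|\psi|-|\Phi_\zeta|\big)\le\int_{V_k^2}|\psi| .$$
The integrand is non-negative, so Fatou's lemma gives $\int\mathcal L_k\le C\|\psi\|$.

Iterating $|\Phi|+\mathcal L_k=T_k|\Phi|+|\psi|$ along the $h_j$, and applying the triangle inequality to (2), gives
$$\mathcal L_l\le\sum_jh_j^*\mathcal L_k.$$

Let $A$ consist of the disc $|z-ia|<a/2$ in each normalized plane, for a small fixed $a$. Its copy $A_J\subset W_J$ lies within $\kappa|J|/3$ of $J$, at distance comparable to $|J|$ from the real line.

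By (T2), copies of the same level are disjoint. If copies of different levels meet, their hulls are nested and of comparable length, so the levels differ by a bounded amount. The copies therefore have bounded overlap, and
$$\sum_{l>k}\int_A\mathcal L_l\le C\|\psi\|.\tag{3}$$

**Step 3: a growth bound.** Let $H$ be the upper or lower half of a component of $V_k^2$, with hyperbolic density $\rho$. All inverse branches of iterates of $G_k$ are univalent on $H$, and their images avoid $\mathbb R$.

The set $G_k^{-1}(\mathbb R)$ contains an arc through $0$ tangent to the imaginary axis. Choose $z_0\in H$ on this arc, at a small fixed distance from $0$ in the coordinates of level $l$. Every inverse branch of positive length omits $z_0$.

Let $B(R)$ be the hyperbolic ball about $z_0$, and put $M(R)=\sup_{B(R)}|\Phi|/\rho^2$.

Fix a small $\eta>0$. Stop a backward orbit of $z_0$ at its first return to $B(2\eta)$. Let $\mathcal S$ be the set of branches ending at a stop. Let $\mathcal U$ be the set of branches not yet stopped, including the identity. Then
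$$\Phi=\sum_{h\in\mathcal U}h^*\psi+\sum_{h\in\mathcal S}h^*\Phi\quad\text{on }H.$$

Within each of $\mathcal U$ and $\mathcal S$, the sets $h(B(\eta))$ are disjoint. This is clear for branches of equal length. Suppose the images under branches of lengths $m<m'$ meet, and apply $G_k^m$. The initial segment of length $m'-m$ of the longer branch then sends $B(\eta)$ to a set meeting $B(\eta)$. By the Schwarz lemma it sends $z_0$ into $B(2\eta)$. This contradicts the stopping rule.

The images for $\mathcal U$ have bounded total Euclidean area. Those for $\mathcal S$ lie in $B(3\eta)$ and have bounded total hyperbolic area. For $R\ge1$ and $z\in B(R)$, Koebe's theorem now gives
$$\sum_{\mathcal U}\frac{|h'(z)|^2}{\rho(z)^2}\le e^{CR},\qquad \sum_{\mathcal S}\|Dh(z)\|_{\rm hyp}^2\le e^{CR}.$$

A branch $h\in\mathcal S$ omits $z_0$ but sends it into $B(2\eta)$. By the one-quarter theorem, $\|Dh\|_{\rm hyp}\le C\eta\le1/2$ on $B(1)$. It is at most $1$ everywhere, so $h(B(R))\subset B(R-1/4)$ for $R\ge1$. Consequently
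$$M(R)\le e^{CR}\big(\|\psi\|+M(R-\tfrac14)\big).$$
By iteration, $M(R)\le e^{CR^2}(\|\psi\|+M(1))$.

Let $Q=\|\psi\|+\max M(1)$, with the maximum over the $2b$ half-discs. Near $0$ we have $\rho\asymp1/|\operatorname{Im}z|$. In the coordinates of level $l$ we obtain
$$\log|\Phi/Q|\le C\big(1+\log^2|\operatorname{Im}z|\big)\quad\text{on }V_l^0\setminus\mathbb R .$$
The right side is integrable. By the sub-mean inequality, $\Phi/Q$ is uniformly bounded at any definite distance from $\partial V_l^0$ and from the hulls. By the maximum principle, $\psi_l/Q$ is uniformly bounded on $V_l^1$.

**Step 4: little cancellation implies little mass.** Consider any sequence of triples $(k,l,\psi)$ with $Q^{-1}\int_A\mathcal L_l\to0$. We claim that
$$\max M(1)/Q\to0,\qquad\|\psi_l\|/Q\to0.\tag{4}$$

Pass to limits $G,\varphi,\xi$ of $G_l,\ \Phi/Q,\ \psi_l/Q$. Then $\varphi$ is holomorphic off the limiting hulls, $\xi$ is holomorphic on $V^1$, and on $A$,
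$$\varphi=T\varphi+\xi,\qquad|\varphi|=T|\varphi|+|\xi| .$$
So all the summands have the same argument. By the open mapping theorem, each is a non-negative constant multiple of $\varphi$.

Suppose $\xi\not\equiv0$ in plane $i$. Then $\varphi$ is a positive multiple of $\xi$ there. Going forward around the cycle, $\varphi$ is non-zero in every plane, and $G^*\varphi$ is a positive multiple of $\varphi$ in each. By analytic continuation, $g=G^b$ satisfies $g^*\xi=\mathrm{const}\cdot\xi$ near $K_i$, with a positive constant. Hence
$$\operatorname{ord}_z\xi=\deg_zg\cdot\operatorname{ord}_{g(z)}\xi+2(\deg_zg-1).$$
It follows that the critical point $0$ is not periodic, and that $\xi$ vanishes on its entire backward orbit. That orbit is an infinite subset of the compact set $K_i$, a contradiction.

Thus $\xi\equiv0$. Inequality (1) at level $l$ gives $\varphi\equiv0$, which proves (4).

**Step 5: conclusion.** By (4), there is $c>0$ such that either $\int_A\mathcal L_l\ge cQ$ or $\max M(1)\le Q/2$. In both cases, using (3), $Q\le C\|\psi\|$. Therefore $\|\psi_l\|\le C\|\psi\|$ for all $l>k$.

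By (3), some $l\in(k,k+N]$ has $\int_A\mathcal L_l\le CQ/N$. Given $\varepsilon>0$, (4) then gives $\|\psi_l\|\le\varepsilon\|\psi\|$ once $N$ is large. Restarting the series at level $l$ gives $\|\psi_{k+N}\|\le C\varepsilon\|\psi\|$. Choose $C\varepsilon\le1/2$ and iterate. ∎

## 4. Expansion and a dichotomy for families

Write $G=G_0$, $U=V_0^4$ and $V=V_0^3$. Let $\Phi$ be the series of some $\psi$ at level $0$. For $w$ holomorphic near the critical hulls of level $k$, put
$$\langle\Phi,w\rangle_k=\oint\Phi\,\frac{w}{G_k'}\,dz ,$$
where the contours surround those hulls.

Let $v$ be holomorphic near $\overline U$. Let $v_k$ be the $t$-derivative at $0$ of the level-$k$ return map of $G+tv$, in the fixed coordinates of level $k$. On a component with return time $m$,
$$v_k/G_k'=\sum_{j=0}^{m-1}(G^j)^*(v/G')$$
as vector fields.

Integrate this against $\Phi$ and change variables by $G^j$ in the $j$-th term. For $j\ge1$, the push-forward of $\Phi$ along the cycle differs from $\Phi$ by a holomorphic differential on the corresponding $W_J$, as in (2). The field $v/G'$ is holomorphic there. So the $j$-th term equals the integral of $\Phi v/G'$ around $J$. Summing over all hulls gives
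$$\langle\Phi,v_k\rangle_k=\langle\Phi,v\rangle_0 .$$

The same change of variables gives
$$\langle\Phi,\ \alpha\circ G_k-G_k'\alpha\rangle_k=\oint(T_k\Phi-\Phi)\,\alpha\,dz=-\oint\psi_k\,\alpha\,dz.\tag{5}$$
This vanishes when $\alpha$ is affine. By (1), $|\Phi|\le C\|\psi_k\|$ on $\partial V_k^3$. Proposition 2 therefore implies, for every affine field $a$,
$$|\langle\Phi,v\rangle_0|\le C\theta^k\|\psi\|\,\|v_k+a\circ G_k-G_k'a\|.\tag{6}$$

Call $v$ a *non-zero vertical vector* if $v=\alpha\circ G-G'\alpha$ near $\partial U$, where $\alpha\not\equiv0$ is holomorphic on a neighbourhood of the complement of $U$ and vanishes at infinity.

**Theorem C.** *In any tower, whatever its combinatorics, every non-zero vertical vector satisfies*
$$\inf_{a\ \mathrm{affine}}\|v_k+a\circ G_k-G_k'a\|\ge c(v)\,\theta^{-k}\qquad(k\ge1),$$
*with $c(v)>0$.*

*Proof.* Formula (5) holds at level $0$, using the contours $\partial U$ and $\partial V$. Some Laurent coefficient of $\alpha$ is non-zero, so a polynomial $\psi$ makes the pairing non-zero. Apply (6). ∎

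For a perturbation of $G$ with the same critical orders, its *renormalization of level $k$* is the corresponding return map, normalized by affine coordinates that continue those of $G_k$.

**Lemma 3.** *Let $g_t$ be a holomorphic motion of the planes over a ball. Suppose $\widetilde F_t=g_tGg_t^{-1}$ is holomorphic near $g_t(\overline U)$.*

1. *There is $\delta>0$ such that, for $|t|<\delta$ and all $k\ge1$, the renormalization of $\widetilde F_t$ is defined near $\overline{V_k^2}$ and is within $1/2$ of $G_k$ there.*
2. *Every first derivative $v$ of $\widetilde F_t$ at $t=0$ satisfies $\langle\Phi,v\rangle_0=0$ for all $\psi$.*

*Moreover, $K$ supports no non-zero invariant Beltrami differential.*

*Proof.* Express $g_t$ in the coordinates of level $k$, and postcompose by affine maps so that it fixes $0$ and $1$. By Schottky's theorem, these motions are within $C|t|$ of the identity on bounded sets, uniformly in $k$. The conjugated chains are therefore uniformly close to $G_k$, and so are their normalizations. This proves (1). Cauchy's estimate and (6) give (2).

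Now let $\nu$ be an invariant Beltrami differential on $K$. Let $g_t=z+O(1/z)$ have coefficient $t\nu$, and put $\alpha=\partial_tg_t|_{t=0}$. By part (2) and formula (5), $\alpha$ vanishes near infinity, and hence off $K$. It is continuous and $K$ has empty interior. So $\alpha=0$ and $\nu=\bar\partial\alpha=0$. ∎

A *family through the tower* is a holomorphic family $F_\lambda$ of normalized maps on $V_0^2$, for $\lambda\in\mathbb C^d$ with $|\lambda|<r_0$. We require that $F_0=G$, that $\|F_\lambda-G\|\le1$, and that $F_\lambda$ is real for real $\lambda$.

Let $G_{k,\lambda}$ be its renormalizations. Define $r_k$ as the largest $r\le r_{k-1}$ such that, on $|\lambda|<r$:

* the normalizing coordinates continue holomorphically;
* the return iterates are defined on $V_k^2$ in these coordinates;
* $\|G_{k,\lambda}-G_k\|\le1$.

**Lemma 4.** $r_{k+1}\ge e^{-CP_k}r_k$.

*Proof.* Suppose $\|G_{k,\lambda}-G_k\|\le\eta$. Follow an orbit from a small fixed neighbourhood of $\overline{V_{k+1}^2}$ through the discs $W_J$, $J\in\mathcal J_{k+1}$, until it returns. Use the landing maps as coordinates on these discs. In these coordinates, $G_k$ is $G_{k+1}$ at the first step and the identity at the other steps.

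By Koebe's theorem, the perturbation adds an error at most $C\eta/|J|$ per step, as long as the total error is small. By (T3), both $1/|J|$ and the number of steps are at most $e^{CP_k}$. So if $\eta\le e^{-C'P_k}$, with $C'$ large, the return map and its normalization are defined and within $1$ of $G_{k+1}$.

By the Schwarz lemma we may take $\eta=|\lambda|/r_k$. ∎

We next compare $F_\lambda$ with a quasiconformal deformation of $G$. For small $\lambda$, the map $F_\lambda$ restricts to a chain with range $V$. Use a symmetric cut-off function to define a diffeomorphism $h_\lambda$, holomorphic in $\lambda$. It equals $F_\lambda^{-1}\circ G$ near $\partial U$, and equals the identity outside a thin collar of $\partial U$.

Take the Beltrami coefficient of $h_\lambda$ on $V\setminus U$, pull it back by the iterates of $G$, and extend it by zero. Call the result $\mu_\lambda$. Let $g_\lambda=z+O(1/z)$ have coefficient $\mu_\lambda$, and put
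$$\widetilde F_\lambda=g_\lambda Gg_\lambda^{-1},\qquad H_\lambda=g_\lambda h_\lambda^{-1}.$$

We regard $H_\lambda=z+O(1/z)$ as a map on a neighbourhood of the complement of $U$. There it is holomorphic in $(\lambda,z)$, and
$$H_\lambda\circ F_\lambda=\widetilde F_\lambda\circ H_\lambda\quad\text{near }\partial U.\tag{7}$$

Call the family *trivial* if $H_\lambda\equiv\mathrm{id}$. Then $F_\lambda=g_\lambda Gg_\lambda^{-1}$, so the solenoid is persistent.

**Proposition 5.** *For a non-trivial family there are $C,c>0$ with $r_k\le Ce^{-ck}$.*

*Proof.* Restrict to a line on which $H_t=z+t^e\alpha+O(t^{e+1})$ with $\alpha\not\equiv0$. By (7) and the maximum principle,
$$\widetilde F_t-F_t=t^ev+O(t^{e+1})$$
near $\overline U$, where $v$ is a non-zero vertical vector.

The normalizing affine maps of the two families agree modulo $t^e$. Hence the coefficient of $t^e$ in the difference of their renormalizations has the form $v_k+a\circ G_k-G_k'a$, with $a$ affine. By Lemma 3 and Cauchy's estimate, its norm is at most $C\min(r_k,\delta)^{-e}$. Theorem C gives $r_k\le C\theta^{k/e}$. ∎

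**Lemma 6.** *Let $\lambda$ be small and real. Suppose all real cycles of $F_\lambda$ repel, and $F_\lambda$ is conjugate to $G$ on the real traces of their non-escaping sets by an increasing homeomorphism. Then $H_\lambda=\mathrm{id}$.*

*Proof.* This is Sullivan's pull-back argument. The increasing conjugacy is unique, since itineraries separate points. By (QS), applied to the $b$-th iterates, it is quasisymmetric. Extend it to a symmetric quasiconformal map that equals $h_\lambda$ outside $U$.

Lift this map repeatedly by $G$ and $F_\lambda$ on $U$, keeping it unchanged outside $U$. The lifts exist because critical values correspond. Their dilatations are uniformly bounded, and they stabilize at every point outside $K$. So they converge to a quasiconformal conjugacy.

Its coefficient is $\mu_\lambda$ off $K$, and is zero on $K$ by Lemma 3. It is the identity near infinity, so it equals $g_\lambda$. Thus $g_\lambda=h_\lambda$ outside $U$. ∎

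## 5. Holes in non-trivial families

Call a real chain *trapping* if one of the following holds:

* it has an attracting cycle;
* there are a critical point $c$ and a finite union $Y$ of compact intervals with $c\notin Y$, such that the chain maps $Y\cup\{c\}$ into $\operatorname{int}Y$.

This is an open condition. Every attracting cycle attracts a critical point. So in either case, some critical point of a trapping chain lies in no solenoid.

**Lemma 7.** *Let $F$ be a normalized real chain with non-escaping critical points. Suppose that $F$ is not trapping, its real cycles repel, and no critical orbit is finite. Then each critical point is a limit of real periodic points.*

*Proof.* Suppose an open interval $O$ about a critical point $0$ contains no periodic point. We may take $O$ invariant under the involution $\tau$ satisfying $F\circ\tau=F$.

We use an observation of Coven and Hedlund [CH]. For $m$ divisible by $b$, the function $F^m-\mathrm{id}$ has constant sign on $O$. If $F^m(O)$ meets $O$, then by induction every $F^{jm}-\mathrm{id}$ has this same sign. Taking common multiples shows that all returns to $O$ move in one direction, say to the right. Thus
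$$y,\ F^m(y)\in O\quad\Longrightarrow\quad F^m(y)>\max(y,\tau y)\ge0 .$$
In particular, $0\notin F^m(O)$ for $m\ge1$, and no orbit accumulates at $0$.

Let $O'\subset O$ be a compact interval about $0$, and let $Y$ be the closure of $\bigcup_{m\ge1}F^m(O')$. The endpoints of the intervals $F^m(O')$ lie on finitely many orbits, namely those of $\partial O'$ and of the critical points. Hence $0\notin Y$.

There are no wandering intervals and all real cycles repel. So no interval has all its iterates monotone, and two of the $F^m(O')$ contain the same critical point. It follows that $Y$ is a finite union of non-degenerate intervals. Also $F(Y)\subset Y$ and $F(0)\in Y$.

Let $B$ be the set of points of $\partial Y$ whose orbits stay in $\partial Y$. An interior point of $Y$ can map to $\partial Y$ only if it is critical. Since critical orbits are infinite, $F^{-1}(B)\cap Y=B$ and $F(0)\notin B$.

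The cycles in $B$ repel, and $\partial Y\setminus B$ contains no cycle. We can therefore choose positive weights $u$ on $\partial Y$ such that:

* $|F'(y)|u(y)>u(Fy)$ for $y\in B$;
* $|F'(y)|u(y)<u(Fy)$ whenever $y,Fy\in\partial Y\setminus B$.

Move each $y\in B$ inward by $\eta u(y)$, and every other endpoint outward by $\eta u(y)$. For small $\eta$, the new set is mapped into its interior, contains $F(0)$ in its interior, and omits $0$. So $F$ is trapping, a contradiction. ∎

**Proposition 8.** *Let $F_\lambda$ be a non-trivial family through a tower. Every non-degenerate closed real cube containing $0$ has interior points, arbitrarily close to $0$, at which $F_\lambda$ is trapping.*

*Proof.* Choose a direction pointing into the cube along which $H_\lambda\not\equiv\mathrm{id}$, and write $F_s$ for the restricted family. Suppose no $F_s$ with $s\in[0,\delta]$ is trapping.

The endpoint cycle of $G$ repels, and its critical values are interior to $I$. So for small $\delta$ the critical points of $F_s$ do not escape.

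Call $s$ *regular* if no iterate of $F_s$ has a multiple fixed point and no critical orbit is finite. The parameter $0$ is regular. By analyticity, so are all but countably many $s$. At regular parameters all real cycles repel.

We claim that the set $\Pi$ of itineraries of real periodic points is the same for all regular $s$. Fix $m$ divisible by $b$. No periodic orbit meets a critical point, so the itineraries of real fixed points of $F_s^m$ can change only at a multiple fixed point. This occurs at finitely many parameters.

Near such a point, simple real fixed points have multiplier close to $1$. They are not attracting, so their multipliers exceed $1$. There can thus be at most one of them. Their number has the parity of the multiplicity, so it is the same on both sides of the exceptional parameter. This proves the claim.

A critical value is the minimum of the real image in its plane. For regular $s$, Lemma 7 shows that it is also the infimum of the real periodic points there. Its right-hand limit itinerary is therefore the infimum, in the signed lexicographic order, of the itineraries in $\Pi$ starting in that plane.

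Thus all regular parameters have the same kneading invariants. Itineraries separate points for these maps. By kneading theory [MS, Chapter II], each is conjugate to $G$ by an increasing homeomorphism. Lemma 6 gives $H_s=\mathrm{id}$ for uncountably many $s$, contrary to our choice of direction. ∎

## 6. Proof of Theorem A

**Proposition 9.** *Let $F_\lambda$ be a non-trivial family through the tower of a tempered solenoid. There are $\eta>0$ and infinitely many $n$ such that the real ball $B(0,r_n)$ contains a ball of radius $\eta r_n$ on which $G_{n,\lambda}$ is trapping.*

*Proof.* Put $x_k=\log(r_k/r_{k+1})$. Lemma 4 and Proposition 5 give constants $C_0,c>0$ with
$$0\le x_k\le C_0P_k,\qquad\sum_{k<n}x_k\ge2cn-C.\tag{8}$$

Each $P_k$ is the sum of a block of at most $N$ of the $p_n$. If $P_k>NP$, the largest term of the block exceeds $P$ and is at least $P_k/N$. So $(P_k)$ is tempered too. For a suitable $P$, the numbers
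$$y_k=x_k-c-2C_0P_k\mathbf 1_{\{P_k>P\}}$$
therefore have partial sums that are unbounded above. Also $y_k\le C_0P$ for all $k$, and $y_k\le-C_0P_k$ when $P_k>P$.

We argue as in Pliss's lemma. For each $L$ there are arbitrarily large $n$ with
$$y_n+\dots+y_{n+j-1}\ge0\qquad(1\le j\le L).$$
Otherwise a tail of the sequence would split into blocks of length at most $L$ with negative sums, and the partial sums would be bounded above. For such $n$,
$$r_{n+j}\le e^{-cj}r_n,\qquad P_{n+j-1}\le jP\qquad(1\le j\le L).\tag{9}$$

Let $n,L\to\infty$ along such pairs. By (T1), (T3) and (9), pass to a subsequence along which, for every fixed $j$, the chains $G_{n+j}$, their scales relative to $G_n$, and their hulls converge. The return times are eventually constant.

By (T2) and (T3), the limiting hulls are disjoint, non-degenerate and shrink with $j$. So the limits form a tower. By Montel's theorem we may also assume that $G_{n,r_ns}$ converges, for $|s|<1$, to a family $F^\infty_s$ through that tower.

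This family is non-trivial. Otherwise Lemma 3 would give $\delta>0$ such that all its renormalizations stay within $1/2$ of the limiting chains for $|s|<\delta$. For each fixed $j$, continuity would then give $r_{n+j}\ge\delta r_n/2$ for all large $n$ in the subsequence. This contradicts (9) when $j$ is large.

By Proposition 8, some $F^\infty_s$ is trapping. Since trapping is an open condition, $G_{n,r_ns}$ is trapping on a fixed ball of real $s$ for all large $n$ in the subsequence. ∎

**Proof of Theorem A(1).** Apply Weierstrass preparation locally to $\partial_xf_\lambda$. Outside a countable union $Z$ of proper local analytic subsets of parameter space, each real critical point lies on one of countably many analytic branches $c(\lambda)$ of constant order. The set $Z$ is σ-porous and has dimension at most $d-1$.

For a finite set $S$ of branches, let $E_S$ be the set of $\lambda\notin Z$ at which $S$ is the critical set of a non-persistent tempered even solenoid.

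Fix $\lambda_0\in E_S$. Lemma 1 gives a tower, and the normalized return maps of $f_\lambda$ give a family through it. The family is non-trivial because the solenoid is not persistent.

On the balls of Proposition 9, some critical point in $S$ lies in no solenoid. These balls therefore miss $E_S$. Since $r_n\to0$, the set $E_S$ is porous. There are only countably many $S$. ∎

**Proof of Theorem A(2).** We use a mean-porosity argument; compare [KR]. Suppose the solenoid at $\lambda_0\in E_S$ has bounded type. Then the $P_k$ and $x_k$ are bounded.

By (8), the sums $\Sigma_n=\sum_{k<n}(x_k-c)$ grow at least linearly and have bounded increments. Considering the last time below each height shows that
$$\mathcal N=\{n:\Sigma_{n+j}\ge\Sigma_n\text{ for all }j\ge0\}$$
has positive lower density. For $n\in\mathcal N$, (9) holds for all $j$, with $P=\sup P_k$.

Let $Q_n$ be the half-open dyadic cube containing $\lambda_0$ with side in $(r_n/2,r_n]$. Its generation is $O(n)$, and the $r_n$ decrease geometrically along $\mathcal N$. So the generations of the $Q_n$, $n\in\mathcal N$, have positive lower density.

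Call a dyadic cube *$m$-deficient* if one of its descendants $m$ generations down misses $E_S$. There is $m$ such that $Q_n$ is $m$-deficient for all large $n\in\mathcal N$. If not, take a sequence of counterexamples with $m\to\infty$ and pass to a limit as in Proposition 9. The cubes $(Q_n-\lambda_0)/r_n$ subconverge to a cube containing $0$. Proposition 8 gives a trapping ball inside it, a contradiction.

After increasing $m$, the point $\lambda_0$ has the following property: for all large $N$, at least $N/m$ of its cubes of generation less than $N$ are $m$-deficient. It suffices to bound the dimension of the set $E_{S,m}$ of points of $E_S$ with this property in a fixed unit cube.

For each residue $a\in\{0,\dots,m-1\}$, give mass $2^{-ad}$ to each cube of generation $a$. In steps of $m$ generations, divide the mass of each cube equally among its descendants that meet $E_S$.

For $\lambda\in E_{S,m}$ and large $N$, some residue $a$ accounts for at least $N/m^2$ deficient generations below $N$. Let $N'\in[N,N+m)$ be congruent to $a$ modulo $m$. The cube of generation $N'$ containing $\lambda$ has mass at least
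$$2^{-dN'}(1-2^{-dm})^{-N/m^2}\ge c_m2^{-(d-\delta_m)N},\qquad\delta_m>0.$$
For each residue the total mass is at most $1$, so there are $O(2^{(d-\delta_m)N})$ such cubes. Hence $\dim_HE_{S,m}\le d-\delta_m$. ∎

## 7. Proof of Theorem B

**Polynomials.** Those with a multiple critical point lie in a proper algebraic subset. By (DH), no solenoid is persistent. The same holds in the cubic family, since the affine conjugates of an open set of its members with $a\ne0$ form an open set of real cubics. Apply Theorem A.

**Generic families.** We first show that in any tower the pairing $\langle\Phi,w\rangle_0$ is not identically zero.

Let $X=H^\infty(V_0^2)$ and $X_0=G'X$, a closed subspace of finite positive codimension. For $\varphi\in X_0$, the differential $T_0\varphi$ is holomorphic on $V_0^1$. So $T_0:X_0\to X$ is compact, and $1-T_0:X_0\to X$ has negative Fredholm index. Choose $\psi$ outside its range.

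If $\langle\Phi,w\rangle_0=0$ for every $w$ that is polynomial in each plane, then $\Phi/G'$ extends holomorphically across the hulls. Then $\Phi=\psi+T_0\Phi$ is bounded and lies in $X_0$, contrary to the choice of $\psi$. So some such $w$ has non-zero pairing.

Number the critical points of maps in $\mathcal A$ from left to right. Let $\mathcal A_S$ be the set of maps with a tempered solenoid whose critical points are those indexed by $S$. Take $f\in\mathcal A_S$, and choose its tower so deep that all the discs along the cycle lie in $D$.

On a critical hull with return time $m$, the variation of the return map of $f+tu$ is
$$\sum_{j=0}^{m-1}(f^{m-1-j})'(f^{j+1}z)\,u(f^jz).$$
The coefficient of $u(z)$ does not vanish, and the hulls are disjoint. By Runge's theorem, a polynomial $u$ vanishing at $\pm1$ can be chosen so that this variation approximates $w$ near the critical hulls. Its pairing with $\Phi$ is then non-zero. By linearity we may take $u$ real. Normalizing the return map does not change the pairing, by (5).

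Lemma 3(2) shows that $f+tu$ gives a non-trivial family. By Proposition 9, there are arbitrarily small $t$ for which a renormalization of $f+tu$ is trapping. A neighbourhood of such a map in $\mathcal A$ misses $\mathcal A_S$. So $\mathcal A_S$ is nowhere dense, and the maps with a tempered solenoid form a meagre subset of $\mathcal A$.

Evaluation at a fixed real parameter is a continuous open map on the space of families. A generic family therefore has no tempered solenoid at any rational parameter. In particular it has no persistent one, and Theorem A applies. ∎
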